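# Blow-up in the integrate and fire model is generically a synchronization

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the excitatory mean field integrate-and-fire model the firing rate can diverge in finite time, and this singularity is conjectured to be a synchronization of the network. We prove that the conjecture holds for generic initial data and fails for some exceptional ones. Every blow-up has an order $\ell\ge2$, which determines its rate, and a positive fraction of the neurons fire together exactly when $\ell$ is even. At order two the firing rate obeys a universal law of the iterated logarithm. The data of order two form an open set, while those of order $\ell\ge3$ lie on countably many Lipschitz graphs of codimension $\ell-2$. Every order occurs.

## 1 Introduction

In the mean field description of a large excitatory network [2], the membrane potential of a typical neuron follows
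$$dX_t=(-X_t+bN(t))\,dt+\sqrt2\,dB_t$$
below a threshold $V_F$, and it is reset to $V_R<V_F$ on reaching the threshold. Here $N(t)$ is the mean firing rate and $b>0$ is the connectivity. The density of $X_t$ solves the Fokker-Planck equation
$$
\begin{aligned}
&\partial_tf+\partial_x[(-x+bN(t))f]-\partial_x^2f=N(t)\,\delta(x-V_R),\qquad x<V_F,\\
&f(V_F,t)=0,\qquad N(t)=-\partial_xf(V_F,t),\qquad f(x,0)=f_{\rm in}(x).
\end{aligned}\tag{1.1}
$$
Any other constant diffusion coefficient reduces to this case by a scaling of $x$.

Solutions of (1.1) may blow up in finite time [3], and they do so through the divergence of $N$ [6]. The blow-up is usually read as a multiple firing event, in which a macroscopic part of the network fires at once. This reading underlies the physical solutions of [8] and the random discharge regularization of [4]. Liu, Wang, Xie, Zhang and Zhou [16] proved that the random discharge model converges in the linear case, and they record the link between blow-up and synchronization as a conjecture. In [10] the same regularization is used to continue nonlinear solutions past the blow-up. These works do not decide whether a divergence of $N$ actually produces a synchronous event. The speed of the divergence is also unknown, and the survey [7, Section 1.5] describes it as poorly understood. A generic rate $(T-t)^{-1/2}$ is known for a different model, with activity-dependent noise [20].

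Without leak and reset, (1.1) becomes the supercooled Stefan problem. For that problem Herrero and Velázquez [15] derived the asymptotics near blow-up, and found an iterated logarithm law together with a family of power laws. The list of behaviors in Theorem 2.1 below is theirs. They conjectured that the first behavior occurs for an open set of data, a question recalled as open in [11]. The regularity theory in [9, 11, 18] describes the singular points of the Stefan problem, but it does not say which of them are typical.

The main contribution of this paper is to determine which singularities of (1.1) are typical, and so to settle the synchronization conjecture for the first blow-up. We first classify the blow-ups, with pointwise asymptotics for $N$. We then show that the iterated logarithm law is stable, that all other laws have positive codimension, and that each of them occurs.

Several of our tools are borrowed. The double primitive of the density and the role of its negativity set come from [13]. Our barrier imitates the directional monotonicity argument for the obstacle problem [5]. The integral (3.12) is the one in Petrovsky's test [19], and Lemma 3.4 is modeled on an ODE lemma of Merle and Zaag [17]. The plan of destroying degenerate blow-up patterns by prescribed perturbations goes back to the semilinear heat equation [14].

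Section 2 states the results. Section 3 proves the classification, Section 4 proves the main theorem, and Section 5 discusses what remains open. Two technical proofs are deferred to the Appendix. The letters $c$ and $C$ denote positive constants that may change from line to line.

## 2 Preliminaries and main results

We write $d=V_F-V_R$ and assume throughout that
$$b>0,\qquad b\ne d.$$
The second condition is used only in Lemma 3.1.

Let $\mathcal X$ be the separable Banach space of functions $f\in C^1((-\infty,V_F])$ such that $f(V_F)=0$, $f$ and $f'$ tend to zero at $-\infty$, and
$$\|f\|=\sup|f'|+\int(1+|x|)|f|\,dx<\infty.$$
Let $\mathcal D\subset\mathcal X$ be the closed set of probability densities. By [6, Theorem 1.1], each $f_{\rm in}\in\mathcal D$ generates a unique classical solution on a maximal interval $[0,T)$. The solution is a probability density, $N$ is continuous and nonnegative, and $N$ is unbounded if $T<\infty$.

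If a fraction $\eta$ of the network fires, every potential increases by $b\eta$. The size of the cascade at time $T$ is therefore defined in [8] as
$$\Delta=\inf\Big\{\eta>0:\ \int_{V_F-b\eta}^{V_F}f(x,T)\,dx<\eta\Big\},\qquad f(x,T)=\lim_{t\uparrow T}f(x,t).$$
We call the blow-up *synchronous* if $\Delta>0$ and *silent* if $\Delta=0$. This distinction depends only on $f(\cdot,T)$ near $V_F$, and we use it for all $b$.

**Theorem 2.1 (Classification).** *Suppose that $T<\infty$. Then $f(x,T)$ exists for $x$ near $V_F$, and exactly one of the following holds as $t\uparrow T$ and $y\downarrow0$.*

*(i) (Order 2.)*
$$N(t)\sim\frac1b\sqrt{\frac{\log\log\frac1{T-t}}{T-t}},\qquad bf(V_F-y,T)-1\sim\frac1{2\log\log\frac1y}.$$

*(ii) (Order $\ell\ge3$.) For an integer $\ell\ge3$ and some $\gamma>0$,*
$$N(t)\sim\frac{\gamma^{-1/\ell}}{b\ell}(T-t)^{-1+1/\ell},\qquad bf(V_F-y,T)-1\sim(-1)^\ell\ell(\ell-1)\gamma\,y^{\ell-2}.$$

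*In particular, the blow-up is synchronous if and only if its order is even.*

Let $\Sigma_\ell\subset\mathcal D$ be the set of data whose solution blows up with order $\ell$. Let $\mathcal T$ be the space of functions in $C_c^\infty((-\infty,V_F))$ with zero integral. We say that $E\subset\mathcal D$ has *codimension at least $k$* if there are a $k$-dimensional space $Y\subset\mathcal T$ and a constant $C$ such that
$$\|f-\tilde f\|\le C\operatorname{dist}(f-\tilde f,Y)\qquad\text{for all }f,\tilde f\in E.\tag{2.1}$$
Such a set lies in the graph of a Lipschitz map from a closed complement of $Y$ into $Y$.

**Theorem 2.2 (Main theorem).**

*(i) (Stability.) The set $\Sigma_2$ is open in $\mathcal D$. The blow-up time is continuous at every datum of even order.*

*(ii) (Codimension.) For $\ell\ge3$, the set $\Sigma_\ell$ is a countable union of sets of codimension at least $\ell-2$.*

*(iii) (Generic synchronization.) For every $t_0>0$, the set $\{T>t_0\}\cup\Sigma_2$ is open and dense in $\mathcal D$. Outside a meager set of data, the solution is either global or has a synchronous blow-up of order 2.*

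*(iv) (Existence.) The set $\Sigma_\ell$ is nonempty for every $\ell\ge2$. In particular, silent blow-ups exist.*

The proofs are organized as follows.

- In Sections 3.1–3.4 we derive a scalar identity at the blow-up time, and read off from it the cumulative firing and the final profile.
- In Section 3.5 a barrier turns this into the pointwise law for $N$.
- In Section 4.1 we show that order 2 is detected by the monotonicity of the density near the threshold, and that this property is stable.
- In Section 4.2 we show that the difference of two solutions of order $\ell$ obeys $\ell$ constraints. Two are absorbed by the time and the place of the blow-up. Backward uniqueness shows that the other $\ell-2$ restrict the initial data.
- In Section 4.3 we construct solutions of each order by a topological argument.

## 3 The blow-up asymptotics

### 3.1 The moving frame

**Lemma 3.1.** *If $T<\infty$, then $\int_0^TN\,dt<\infty$.*

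*Proof.* Let $\varphi$ be smooth, convex and nonincreasing, equal to zero for $x\ge V_R$, and affine but not constant near $-\infty$. Then
$$\frac d{dt}\int\varphi f=\int\big((-x+bN)\varphi'+\varphi''\big)f\le C.$$
Hence $\int|x|f$ is bounded on $[0,T)$. The claim follows by integrating $\frac d{dt}\int xf=-\int xf+(b-d)N$. ∎

We use the change of variables of [6], with time counted backward from a reference time $T_*$:
$$\kappa=e^{T_*-t},\quad r=\frac{1-\kappa^{-2}}2,\quad R'(r)=\kappa(bN-V_F),\quad y=\frac{x-V_F}\kappa+R(r),\quad u=b\kappa f.\tag{3.1}$$
Thus $r$ decreases as $t$ increases, $d\kappa/dr=\kappa^3$, and $R'\ge-C$. We call the curve $y=R(r)$ the *front*, and extend $u$ by zero beyond it. Put $\mathcal H=-\partial_r-\partial_y^2$, and call a function caloric if $\mathcal H$ annihilates it. Then $\int u\,dy=b$ and
$$\mathcal Hu=m(\delta_{R_1}-\delta_R),\qquad R_1=R-\frac d\kappa,\qquad m=-u_y(r,R)=b\kappa^2N=\kappa R'+V_F\kappa^2.\tag{3.2}$$

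Define
$$w(x,t)=\int_x^{V_F}(z-x)\big(\mathbf 1_{z>V_R}-bf(z,t)\big)dz,\qquad W(r,y)=\kappa^{-1}w(x,t),\qquad q=-W_y,\tag{3.3}$$
with $w=0$ for $x>V_F$. Equivalently,
$$W=\frac\kappa2\big[(R-y)_+^2-(R_1-y)_+^2\big]-\int_y^\infty(z-y)u\,dz.$$
When $\mathcal H$ is applied to this expression, the terms containing $R'$ cancel by (3.2). With $Q_v(r,z)=\kappa-v\kappa^2z+\kappa^3z^2/2$, we obtain
$$\mathcal HW=-Q\,\mathbf 1_{y<R}+Q_{V_R}(r,R_1-y)\mathbf 1_{y<R_1},\qquad Q(r,y):=Q_{V_F}(r,R-y).\tag{3.4}$$
Both $W$ and $q$ vanish on the front. For $R_1<y<R$ we have
$$W_{yy}=\kappa-u,\qquad W_r=Q-W_{yy}=u+O(R-y).\tag{3.5}$$

Fix $L\in(0,d/8)$ and $K_0$ so that $1/2\le Q\le2$ and $|Q_y|\le K_0/4$ whenever $|R-y|\le2L$ and $|r|$ is small. For $K\ge K_0$ and $\sigma\in\mathbb R$, the functions $Z^\pm=\pm(q-\sigma u)-KW$ satisfy
$$\mathcal HZ^\pm\ge K/4\ \text{ for }0<R-y<2L,\qquad Z^\pm=0\ \text{ and }-Z^\pm_y=\pm(\kappa-\sigma m)\ \text{ on the front}.\tag{3.6}$$
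A sign for $Z^\pm$ near the front therefore gives a bound for $m$.

For the rest of Section 3 we assume that $T<\infty$. We take $T_*=T$ and $R(0+)=0$, which Lemma 3.1 allows, and call this the *own frame* of the solution. Choose $r_0$ so small that $|R|\le L/20$ and $R_1\le-d/2$ on $(0,r_0]$. Let $G(r,y)=(4\pi r)^{-1/2}e^{-y^2/4r}$. Duhamel's formula gives
$$u(r,y)=u_{\rm reg}(r,y)-\int_r^{r_0}m(r')\,G(r'-r,R(r')-y)\,dr'.\tag{3.7}$$
The term $u_{\rm reg}$ is produced by $u(r_0,\cdot)$ and by the reset source. Since $\int m<\infty$, all its derivatives are bounded for $r\le r_0/2$ and $|y|\le d/4$. So $u$ is bounded there, and it extends smoothly to $r=0$ for $y<0$.

Let $P$ be the quadratic polynomial in $y$ with $\mathcal HP=-Q$ and $P(0,\cdot)=0$. Then $P_{yy}=\kappa-1$. For $|y|\le L$ and $r_0$ small, we also have $P\asymp r$ and $P_y=O(r)$. The function $V=W-P$ satisfies $\mathcal HV=Q\mathbf 1_{y>R}$ for $|y|<L$. Hence
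$$V=A+J,\qquad J(r,y)=\int_r^{r_0}\!\!\int_{R(r')}^LG(r'-r,z-y)\,Q(r',z)\,dz\,dr',\tag{3.8}$$
where $A$ is bounded and caloric, and so is smooth up to $r=0$ for $|y|\le L/2$. Note that $V_{yy}=1-u$ to the left of the front. The function $V(0,\cdot)=W(0,\cdot)$ is $C^1$ and vanishes for $y\ge0$.

### 3.2 The front is faster than diffusion

**Lemma 3.2.** *$R(r)/\sqrt r\to+\infty$ as $r\to0$.*

*Proof.* Suppose that $R(r_k)\le M\sqrt{r_k}$ along a sequence $r_k\to0$. Let $\bar u$ be the upper limit of $u$ at $(0,0)$. We start Duhamel's formula at $r_k$ and drop the negative term, which gives
$$\bar u\le\int G(r_k,z)u(r_k,z)\,dz+C\int_0^{r_k}m\,dr.$$
Letting $k\to\infty$ yields $\bar u\le\bar u\int_{-\infty}^MG(1,z)\,dz$. So $\bar u=0$.

Choose $y_2\le\min(L,1/(4K_0))$ and $r_2$ so that $u\le1/2$ and $|R|\le y_2/2$ for $r\le r_2$ and $y\ge-y_2$. In this region $-q_y\ge1/2$. Therefore $q\ge(R-y)/2$ and $K_0W\le K_0(R-y)q\le q/2$. For small $\sigma>0$, the function $q-\sigma u-K_0W$ is then nonnegative on $y=-y_2$ and on $r=r_2$. The minimum principle and (3.6) give $m\le\kappa/\sigma$, which contradicts the blow-up. ∎

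### 3.3 A dichotomy at the blow-up time

Decrease $r_0$ so that $R\ge4\sqrt r$ on $(0,r_0]$, and put
$$\lambda(r)=\frac{R(r)^2}{4r},\qquad S(y)=\sup\{r\le r_0:R(r)\le y\}.$$
Fix $\varepsilon\in(0,1)$. Lemma 3.2 and $R'\ge-C$ give, for small $y$ and $r$,
$$
\begin{gathered}
S(y)=o(y^2),\qquad R>y\text{ on }(S(y),r_0],\qquad R\le(1+o(1))y\text{ on }(0,S(y)],\\
S((1-\varepsilon)R(r))\le r\le S(R(r)).
\end{gathered}\tag{3.9}
$$

We estimate the derivatives of $J$ with the elementary bound
$$\int_\delta^\infty|\partial_z^jG(h,z)|\,dz\le C_j\delta^{-j}e^{-\delta^2/8r'},\qquad0<h\le r'.\tag{3.10}$$
If $r$ is small, $y\le(1-\varepsilon)R(r)$ and $r'\ge r$, we may take $\delta=\varepsilon R(r')/2$. The time $r'$ then contributes at most $CR(r')^{-j}e^{-c\lambda(r')}$ to $\partial_y^jJ(r,y)$.

Write $J(0,y)=\int_0^{r_0}k(r,y)\,dr$, where $k(r,y)=\int_R^LG(r,z-y)Q\,dz$. Since $Q\to1$ at the origin and $\lambda\to\infty$, Gaussian tail asymptotics give
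$$k_{yy}(r,0)\sim\frac1r\sqrt{\frac\lambda{4\pi}}\,e^{-\lambda},\qquad k(r,0)+Rk_y(r,0)=o(R^2)\,k_{yy}(r,0).\tag{3.11}$$
For $y\le0$ we have $k_{yy}>0$, and $J_{yy}(0,y)=1-u(0,y)-A_{yy}(0,y)$ is bounded for $y<0$. By Fatou's lemma,
$$B(r):=\int_0^rk_{yy}(r',0)\,dr'<\infty.\tag{3.12}$$

For $y_j=2^{-j}$ and $j\ge j_0$, with $j_0$ large, set
$$\theta_j=\frac{S(y_j)}{y_j^2},\qquad\beta_j=B(S(y_j)),\qquad\eta_j=y_j+\sum_{i=j_0}^j2^{i-j}\theta_i^2.$$
All three sequences tend to zero. We have $\eta_{j+1}=\eta_j/2+\theta_{j+1}^2$ and $\theta_{j+1}\le4\theta_j$, so $\eta_{j+1}\asymp\eta_j$. Put $\eta(y)=\eta_j$ for $y_{j+1}<y\le y_j$.

On $(S(y_{i+1}),S(y_i)]$ we have $R>y_i/2$ and $e^{-c\lambda}\le C\theta_i$, and this interval has length at most $\theta_iy_i^2$. Summing over $i$ gives the first of the following bounds, and a single interval gives the second:
$$y\int_{S(y)}^{r_0}R^{-3}e^{-c\lambda}\,dr\le C\eta(y),\qquad0\le\beta_j-\beta_{j+1}\le C\eta_j.\tag{3.13}$$

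**Lemma 3.3.** *Let $I(y)=\int_0^{S(2y)}k(r,y)\,dr$. Then $A_{yy}(0,0)+B(r_0)=0$, and as $y\downarrow0$,*
$$I(y)=(1+o(1))\frac{y^2}2B(S(2y))+O(y^2\eta(y)).\tag{3.14}$$
*Moreover, for each fixed $\varepsilon\in(0,1)$,*
$$(1-o(1))S((1-\varepsilon)y)\le I(y)\le(1+o(1))S((1+\varepsilon)y)+o(S(2y)).\tag{3.15}$$

*Proof.* Let $r\le S(2y)$, so that $\sqrt r=o(y)$. Uniformly in such $r$, we have $k\le1+o(1)$. Also $k\to1$ if $r\le S((1-\varepsilon)y)$, and $k\to0$ if $r>S((1+\varepsilon)y)$. This proves (3.15).

For $y>0$ we have $A(0,y)+\int k(r,y)\,dr=0$, and the derivative of the left side vanishes at $y=0$. We subtract from $A(0,\cdot)$ and from each $k(r,\cdot)$ its Taylor polynomial of degree two at $0$. By (3.10) and (3.13), the remainders from $A$ and from $r>S(2y)$ contribute $O(y^2\eta(y))$. By (3.11), those from $r\le S(2y)$ contribute $I(y)-(1+o(1))y^2B(S(2y))/2$. The subtracted polynomials add up to $(A_{yy}(0,0)+B(r_0))y^2/2$. All the other terms are $o(y^2)$, so this last one vanishes, and (3.14) follows. ∎

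**Lemma 3.4.** *Either $\eta_j=o(\beta_j)$, or $S(y)=O(y^3)$.*

*Proof.* Take $y=y_{j+1}$ and $\varepsilon=1/2$ in Lemma 3.3. This gives $\theta_{j+2}\le C(\beta_j+\eta_j)$. We shift the index, using (3.13) and $\eta_{j-1}\le2\eta_j$, and find
$$\theta_{j+1}\le C(\beta_j+\eta_j),\qquad\beta_{j+1}\ge\beta_j-C\eta_j,\qquad\eta_{j+1}\le\tfrac12\eta_j+C(\beta_j+\eta_j)^2.$$

Suppose that $\beta_j/\eta_j$ is bounded. Then $\eta_{j+1}\le\eta_j(\frac12+C\eta_j)$. So $\eta_j$ is summable, and the same inequality then gives $\eta_j=O(2^{-j})$. Hence $\theta_j=O(2^{-j})$.

Otherwise, fix a large $M$ and take a large $j$ with $\eta_j\le\beta_j/M$. Then $\beta_{j+1}\ge\frac34\beta_j$ and $\eta_{j+1}\le\frac34\beta_j/M$. The inequality $\eta_j\le\beta_j/M$ thus persists for all later indices. Since $M$ is arbitrary, $\eta_j=o(\beta_j)$. ∎

### 3.4 The two regimes

**Proposition 3.5.** *There is an integer $\ell\ge2$ such that*
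$$R(r)\sim2\sqrt{r\log\log(1/r)}\quad(\ell=2),\qquad R(r)\sim(r/\gamma)^{1/\ell}\quad(\ell\ge3),$$
*and $f(\cdot,T)$ is as stated in Theorem 2.1. For each $\varepsilon>0$, uniformly in $|y|\le(1-\varepsilon)R(r)$ as $r\to0$,*
$$W=O(r),\qquad u\to1,\qquad q=\frac{\ell r}R\Big(\big(y/R\big)^{\ell-1}+o(1)\Big).\tag{3.16}$$

*Proof. Case 1: $\eta_j=o(\beta_j)$.* By (3.13), $B(S(2y))\sim B(S(y))$. Lemma 3.3 then gives $S(y)\sim y^2B(S(y))/2$. By (3.9), this means that $\lambda(r)\sim1/(2B(r))$.

Set $X=1/(2B)$ and $s=\log(1/r)$. By (3.11),
$$\frac{dX}{ds}=2X^2rB'(r)=e^{-(1+o(1))X}.$$
For any $\varepsilon>0$ and large $s$, the derivative of $e^{(1+\varepsilon)X}$ is at least one and that of $e^{(1-\varepsilon)X}$ is at most one. So $X\sim\log s$, which is the claimed law for $R$.

For $y<0$, the first assertion of Lemma 3.3 gives
$$V_{yy}(0,y)=O(|y|)+\int_0^{r_0}\big[k_{yy}(r,y)-k_{yy}(r,0)\big]dr.$$
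By (3.13), the times $r>S(|y|)$ contribute $O(\eta(|y|))$. By (3.10) with $\delta=|y|$, the remaining times contribute $-B(S(|y|))+O(\eta(|y|))$. Therefore
$$u(0,y)-1=-V_{yy}(0,y)\sim B(S(|y|))\sim\frac1{2\log\log(1/|y|)}.$$

To prove (3.16), write $R=R(r)$ and $B=B(r)\sim2r/R^2$. At the point $(0,-R)$, the formula just proved gives $V_{yy}\sim-B$, $V_y\sim BR$ and $V=O(r)$. Follow the path from $(0,-R)$ to $(r,-R)$, and then to $(r,y)$. Along it,
$$\partial_y^jV=o(BR^{2-j}),\qquad j=3,4.$$
Indeed, the sources at times $r'\ge r$ are controlled by (3.13), and those at times $r'<r$ by (3.10) with $\delta=R$. Integrating along the path with $V_r=-V_{yy}$, we obtain $V_{yy}\sim-B$, $V_y=-By+o(BR)$ and $V=O(r)$ at $(r,y)$. Since $P$ and $P_y$ are $O(r)$, this is (3.16) with $\ell=2$.

*Case 2: $S(y)=O(y^3)$.* Now $\lambda\ge cr^{-1/3}$. By (3.10), every derivative of $V$ is bounded on
$$\Omega_\varepsilon=\{r\text{ small},\ -L/2\le y\le(1-\varepsilon)R(r)\}.$$
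Let $v_j=\partial_y^jV(0,0-)=\partial_y^jA(0,0)+\int\partial_y^jk(r,0)\,dr$. We know that $v_0=v_1=v_2=0$. Appendix A shows that some $v_j$ is nonzero. Let $\ell\ge3$ be the first such index, and put $\gamma=-v_\ell/\ell!$.

We repeat the proof of (3.14) with Taylor polynomials of degree $\ell$. Their integrals over $r\le S(2y)$ are smaller than every power of $y$, and so $I(y)=\gamma y^\ell+O(y^{\ell+1})$. By (3.15), we get $\gamma>0$ and $S(y)=O(y^\ell)$, and then $S(y)\sim\gamma y^\ell$.

Let $p_n$ be the caloric polynomial with $p_n(0,y)=y^n$. Taylor's formula gives, in $\Omega_\varepsilon$,
$$\partial_y^jV=-\gamma\,\partial_y^jp_\ell+O\big((|y|+\sqrt r)^{\ell+1-j}\big),\qquad0\le j\le\ell.\tag{3.17}$$
At $r=0$ this yields the final profile. Since $r=o(R^2)$, it also yields (3.16). ∎

### 3.5 The firing rate

*Proof of Theorem 2.1.* Since $N=m/(b\kappa^2)$ and $r\sim T-t$, it remains to show that $m\sim R/(\ell r)$.

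Fix a small $\varepsilon>0$. For small $r_*$, put $R_*=R(r_*)$, $\sigma=\ell r_*/R_*$ and $K=\varepsilon/R_*$. Consider the region
$$D=\{r_*\le r\le2r_*,\ |y-R_*|\le\varepsilon R_*,\ y\le R(r)\}.$$
We have $R(2r_*)\sim2^{1/\ell}R_*$, so (3.16) applies on the initial side $r=2r_*$. There it gives $q=\sigma(1+O(\varepsilon))$, $u=1+o(1)$ and $KW=O(\varepsilon\sigma)$. Hence, for a fixed large $C_1$ and $\sigma_\pm=(1\mp C_1\varepsilon)\sigma$, the functions
$$Z^\pm=\pm(q-\sigma_\pm u)-KW$$
are nonnegative on that side. Since $u$ is bounded, $|Z^\pm|\le CR_*$ throughout $D$.

For $\bar y\in[(1-\varepsilon/2)R_*,R_*]$, let
$$\Psi=\frac{Kr_*}4e^{-(r-r_*)/r_*}\Big(\cosh\frac{y-\bar y}{\sqrt{r_*}}-1\Big).$$
Then $\Psi\ge0$ and $\mathcal H\Psi\ge-K/4$. With $\rho=R_*/\sqrt{r_*}$, on the sides $|y-R_*|=\varepsilon R_*$ we have
$$\Psi/R_*\ge c\varepsilon\rho^{-2}\big(\cosh(\varepsilon\rho/2)-1\big)\to\infty.$$
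By (3.6) and the minimum principle, $Z^\pm+\Psi\ge0$ in $D$. In particular, $Z^\pm(r_*,\bar y)\ge0$. Letting $\bar y\uparrow R_*$ in (3.6) gives $\sigma_+m(r_*)\le\kappa\le\sigma_-m(r_*)$. Since $\varepsilon$ is arbitrary, the proof is complete. ∎

## 4 Stability and genericity of synchronization

We need the following facts about the flow before blow-up. They are proved in Appendix B.

**Lemma 4.1.** *Let $f_*\in\mathcal D$ and $0<t_1<T(f_*)$.*

*(a) All data in $\mathcal D$ near $f_*$ have $T>t_1$. The functions $N\in C[0,t_1]$ and $f(\cdot,t_1)\in L^1\cap C^1[V_F-d/2,V_F]$ depend continuously on them.*

*(b) There is a bounded linear map $\mathcal L:\mathcal X\to L^1$ with the following property. Let $f_{\rm in},\tilde f_{\rm in}\in\mathcal D$ tend to $f_*$, let $t,\tilde t\to t_1$, and put $h=f_{\rm in}-\tilde f_{\rm in}$. Then, in $L^1(e^{\alpha x}dx)$ for every $\alpha>0$,*
$$w(x,t)-\tilde w(x,\tilde t)=-b\int_x^{V_F}(z-x)\,\mathcal Lh(z)\,dz+(t-\tilde t)\,\partial_tw_*(x,t_1)+o(\|h\|+|t-\tilde t|).$$

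*(c) The closure of $\mathcal L\mathcal T$ contains every $L^1$ function with zero integral.*

### 4.1 Stability

*Proof of Theorem 2.2 (i).* Let $f_*$ have even order and blow-up time $T_*$, and use its own frame. By Theorem 2.1, $W_*(0,y)<0$ on $[-y_0,0)$ for small $y_0\in(0,L/4)$. Hence
$$\mu_*(r):=\max_{-y_0\le y\le R_*(r)}W_*(r,y)\to0\qquad\text{as }r\to0.$$
Take $r_1$ small and put $\delta=4\mu_*(r_1)>0$. For a datum close to $f_*$, we use the frame (3.1) with the same $T_*$ and with $R(r_1)=R_*(r_1)$. In this frame $r$ may become negative.

*Step 1: the perturbed solution blows up soon.* Consider times $r\in[r_1-\delta,r_1]$ before the blow-up. We have $R(r)\le R(r_1)+C\delta$, and $W_r\ge-C$ by (3.5). So $W(r,-y_0)$ stays negative if $r_1$ is small, and the front cannot reach $-y_0$.

Let $\mu(r)$ be the maximum of $W(r,\cdot)$ on $[-y_0,R(r)]$. It is positive, because $W_{yy}=\kappa$ on the front. It is therefore attained at an interior point, where $W_r\ge Q\ge1/2$. Thus $\mu(r)\le\mu(r_1)-(r_1-r)/2$. Since $\mu(r_1)<\delta/2$ for data close to $f_*$, the solution blows up before $r=r_1-\delta$. As $r_1$ can be taken arbitrarily small, $T$ is continuous at $f_*$.

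*Step 2: order 2 implies monotonicity.* Now let $f_*$ have order 2. Then $R_*$ is increasing on $(0,r_0]$ after $r_0$ is decreased. We differentiate (3.7) in $y$. The resulting integrand is nonnegative for $y<R_*(r)$, so Fatou's lemma gives
$$\liminf_{(r,y)\to(0,0)}(-\partial_yu_*)\ge-C+\int_0^{r_0}m_*\frac{R_*}{2r}G(r,R_*)\,dr=\infty.$$
The integral diverges because $m_*\ge r^{-1/2}$ and $e^{-\lambda}\ge(\log r)^{-2}$ for small $r$. We may therefore choose $y_0$ and $r_2$, before choosing $r_1\le r_2/2$, so that $\partial_yu_*\le-1$ for $r\le r_2$ and $-3y_0\le y\le R_*(r)$.

*Step 3: monotonicity persists.* By Lemma 4.1, nearby solutions satisfy $u_y(r_1,\cdot)\le-1/2$ on $[-2y_0,R(r_1)]$. They are caloric in the strip $-3y_0<y<-y_0$ from $r=r_2$ until they blow up, and they have mass $b$. Interior estimates bound $\partial_ru_y(r,-2y_0)$ for $r\le r_2/2$, independently of $r_1$. So $u_y(r,-2y_0)<0$ until the blow-up, provided $\delta$ is small. On the front, $u_y=-m\le0$. The maximum principle now gives $u_y\le0$ for $-2y_0\le y\le R(r)$.

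This excludes every order $\ell\ge3$. Indeed, in the own frame of a solution of that order, (3.17) gives
$$u_y=\gamma\ell(\ell-1)(\ell-2)\,p_{\ell-3}+O\big((|y|+\sqrt r)^{\ell-2}\big).$$
The right side is positive at $y=\xi\sqrt r$ when $\xi$ is large and fixed and $r$ is small. ∎

### 4.2 The codimension of the power laws

Fix $\ell\ge3$. For $n\in\mathbb N$, let $E=E_n$ be the set of data in $\Sigma_\ell$ such that $T>1/n$ and
$$N(t)\le n\big(1+(T-t)^{-1+1/\ell}\big)\ \text{ on }[0,T),\qquad N(t)\ge n^{-1}(T-t)^{-1+1/\ell}\ \text{ on }[T-1/n,T).$$
These sets cover $\Sigma_\ell$. We write every solution in its own frame. Uniformly on $E$, and for small $r$, we then have $R\asymp r^{1/\ell}$ and $R'\asymp m\asymp r^{-1+1/\ell}$. The bounds on $u_{\rm reg}$ are uniform as well.

The blow-up time is continuous on $E$. It is lower semicontinuous by Lemma 4.1. If data in $E$ converged to $f_*$ with $T\ge T(f_*)+\varepsilon$, their firing rates would be uniformly bounded on $[0,T(f_*))$, and so would $N_*$. By dominated convergence, $R(r)$ is also continuous on $E$ for each small $r$.

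**Lemma 4.2.** *For all data in $E$ and all $r$ below a common bound, $W(r,y)>0$ for $0<y<R(r)$.*

*Proof.* Put $z=R(r)-y$ and $v=r^{-1+1/\ell}$. Since $u$ vanishes on the front, (3.7) gives
$$u(r,y)\ge-Cz+\int_r^{r_0}m(r')\big[G(r'-r,R(r')-R(r))-G(r'-r,R(r')-R(r)+z)\big]dr'.$$
The integrand is nonnegative. For $r'-r\in[v^{-2},2v^{-2}]$ we have $m\asymp v$ and $R(r')-R(r)\asymp1/v$, so the bracket is at least $cv\min(1,vz)$. Thus $u\ge c\min(1,vz)-Cz$. Since $v\to\infty$ and $z\le R\to0$, (3.5) shows that $W_r>0$. Finally, $W(S(y),y)=0$. ∎

For $\alpha\ge1$ and $r_1>0$, define
$$\|\varphi\|_\alpha=\int|\varphi|e^{\alpha y}dy,\qquad\Lambda\varphi=\big(\partial_y^j[G(r_1,\cdot)*\varphi](0)\big)_{0\le j<\ell}\in\mathbb R^\ell.$$

**Lemma 4.3.** *There is $C_1=C_1(\ell,n)$ with the following property. If $\alpha$ is large and $r_1$ is small in terms of $\alpha$, then any two solutions with data in $E$ satisfy*
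$$|\Lambda(W-\tilde W)(r_1)|\le C_1\|(W-\tilde W)(r_1)\|_\alpha.\tag{4.1}$$

*Proof.* Take $r_1$ so small that $\alpha^2r_1\le1/2$ and $\alpha R(r_1)\le1$ on $E$. We apply Kato's inequality $\mathcal H|U|\le\operatorname{sign}(U)\mathcal HU$ to $U=W-\tilde W$, with $\mathcal HU$ given by (3.4).

Between the two fronts, Lemma 4.2 gives $\operatorname{sign}(U)\mathcal HU\le-1/2$, and the weight is at least one. To the left of both fronts, $|Q-\tilde Q|\le C(1+|y|)|R-\tilde R|$. The reset terms are supported in $y\le-d/2$. Therefore
$$-\frac d{dr}\|U\|_\alpha\le\alpha^2\|U\|_\alpha-\Big(\frac12-\frac C\alpha-Ce^{-\alpha d/2}\Big)|R-\tilde R|.$$
For large $\alpha$ this yields
$$\int_0^{r_1}|R-\tilde R|\,dr\le8\|U(r_1)\|_\alpha.\tag{4.2}$$

Next, the derivatives of $W(0,\cdot)$ of order less than $\ell$ vanish at $0-$. Duhamel's formula for (3.4) therefore gives
$$0=\Lambda W(r_1)+\int_0^{r_1}F(r,R(r))\,dr.$$
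Here $F(r,R)$ collects the derivatives at $0$ of the convolution of $G(r,\cdot)$ with
$$-Q+Q\mathbf 1_{y>R}+Q_{V_R}(r,R_1-y)\mathbf 1_{y<R_1}.$$
The first term is a polynomial, and the other two are supported at distance at least $cr^{1/3}$ from $0$. So $\partial_RF$ is bounded in the relevant range of $R$. We subtract the identities for the two solutions and use (4.2). ∎

*Proof of Theorem 2.2 (ii).* Since $\mathcal X$ is separable, it suffices to prove (2.1) for the data of $E$ in a neighborhood of a given $f_*\in E$.

With $\kappa=\kappa(r_1)$, we have
$$W(r_1,y)=\kappa^{-1}w\big(V_F+\kappa(y-R(r_1)),\,T-\log\kappa\big).$$
This depends on the datum directly, and also through the two numbers $T$ and $R(r_1)$. At $f_*$, the derivatives with respect to these numbers are
$$-\varphi_0-(R+\kappa^{-2}R')\varphi_{\ell-1}\qquad\text{and}\qquad-\varphi_{\ell-1},$$
where
$$\varphi_0=\kappa^{-2}W_r+W-yW_y,\qquad\varphi_{\ell-1}=W_y,$$
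all evaluated for $f_*$ at $r_1$. For $1\le j\le\ell-2$, let $\varphi_j=\zeta(y)y^j/j!$. Here $\zeta$ is smooth with values in $[0,1]$, is supported in $(-2,R(r_1))$, and equals one on $[-1,R(r_1)/2]$.

All the $\varphi_j$ vanish beyond the front. Since $u$ is bounded near the front and has mass $b$, we have $\|\varphi_j\|_\alpha\le C/\alpha$. As $r_1\to0$, the smoothness of $V$ in $\Omega_{1/2}$ and (3.17) give the following, where $e_0,\dots,e_{\ell-1}$ is the standard basis.

- $\Lambda\varphi_0$ is bounded, and its component along $e_0$ tends to $1$ by (3.5).
- $\Lambda\varphi_j\to e_j$ for $1\le j\le\ell-2$.
- $\Lambda\varphi_{\ell-1}\to-\ell!\,\gamma\,e_{\ell-1}$.

Thus $\Theta_\omega=\sum\omega_j\varphi_j$ satisfies $|\Lambda\Theta_\omega|\ge c_*|\omega|$, with $c_*$ independent of $\alpha$ and of small $r_1$. We now fix $\alpha$ large, and then $r_1$ small, so that Lemma 4.3 holds and
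$$|\Lambda\Theta_\omega|-C_1\|\Theta_\omega\|_\alpha\ge\tfrac12c_*|\omega|.\tag{4.3}$$
For this fixed $r_1$, the map $\Lambda$ is bounded with respect to $\|\cdot\|_\alpha$.

For $1\le j\le\ell-2$, the function $\varphi_j$ is the variation of $W$ caused by the variation $-\varphi_j''$ of $u$, which has zero integral. By Lemma 4.1 (c), it is approximated arbitrarily well by the linearized response to some $h_j\in\mathcal T$. We replace $\varphi_j$ by that response, keeping (4.3) with $c_*/4$ in place of $c_*/2$. In particular, the $h_j$ are linearly independent. Let $Y$ be their span.

Take two data in $E$ near $f_*$, and write
$$f_{\rm in}-\tilde f_{\rm in}=\sum_{j=1}^{\ell-2}\omega_jh_j+e,\qquad\|e\|=\operatorname{dist}(f_{\rm in}-\tilde f_{\rm in},Y).$$
Recall that $T$ and $R(r_1)$ are continuous on $E$. Lemma 4.1 (b) then gives, in the norm $\|\cdot\|_\alpha$,
$$(W-\tilde W)(r_1)=\Theta_\omega+O(\|e\|)+o(|\omega|).$$
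Here $(\omega_0,\omega_{\ell-1})$ is the image of $(T-\tilde T,\,R(r_1)-\tilde R(r_1))$ under a fixed invertible linear map. Comparing (4.1) with (4.3), we find
$$\tfrac14c_*|\omega|\le C\|e\|+o(|\omega|).$$
So $|\omega|\le C\|e\|$ near $f_*$, which proves (2.1). ∎

*Proof of Theorem 2.2 (iii).* A set satisfying (2.1) with $k\ge1$ is nowhere dense in $\mathcal D$. To see this, note that every nonempty open subset of $\mathcal D$ contains a datum that is positive on $(-\infty,V_F)$. It therefore contains a segment in a direction of $Y$. The closure of the set also satisfies (2.1), so it meets this segment at most once.

Thus $\bigcup_{\ell\ge3}\Sigma_\ell$ is meager. By Theorem 2.1, it contains the complement of $\{T>t_0\}\cup\Sigma_2$. The latter set is open by Lemma 4.1 and part (i), and it is dense by Baire's theorem. ∎

### 4.3 Every order occurs

*Proof of Theorem 2.2 (iv).* Fix $\ell\ge3$, then a small $\varepsilon>0$, and then a small $r_1$. In this proof, $o(1)$ refers to $r_1\to0$. We use the frame (3.1) in which $t=0$ corresponds to $r=r_1$ and $R(r_1)=\varrho:=r_1^{1/\ell}$.

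*Step 1: the initial data.* Fix $L'>0$ small in terms of $\ell$, $b$ and $d$. Choose a smooth function $W^0$ on $[-L',\varrho]$ such that

- $W^0=r_1-y^\ell$ for $y\le0.9\varrho$, and $W^0=\kappa(\varrho-y)^2/2$ near $\varrho$;
- $-1\le W^0_{yy}\le\kappa$;
- $-W^0_y\ge c\min(\varrho-y,r_1/\varrho)$ for $y\ge\varrho/2$.

To obtain it, bend the slope $\ell y^{\ell-1}$ down to zero in a layer of width $O(r_1/\varrho)=o(\varrho)$. The lost area is $o(r_1)$, and a small bump restores it. Extend $u=\kappa-W^0_{yy}$ to the left as a smooth compactly supported function with mass $b$ and $0\le u\le3$.

For $\omega\in[-1,1]^\ell$, take the datum with
$$W(r_1,y)=W^0(y)+\varepsilon\,\zeta(y/\varrho)\sum_{j<\ell}\omega_j\varrho^{\ell-j}\frac{y^j}{j!},$$
where $\zeta=1$ on $[-0.8,0.8]$ and $\zeta$ is supported in $(-0.9,0.9)$. These data belong to $\mathcal D$. On $[\varrho/2,\varrho]$ they satisfy $q\ge c\min(\varrho-y,r_1/\varrho)$ and $W\le C\min((\varrho-y)^2,r_1)$, so $q\ge2K_0W$ there.

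Define
$$X_j(r)=\frac{\partial_y^jW(r,0)-r\mathbf 1_{j=0}}{\varepsilon r^{1-j/\ell}},\qquad0\le j<\ell.$$
Then $X(r_1)=\omega$. We call the solution *trapped* as long as it exists, $r>0$, and $|X|_\infty$ has not exceeded one.

*Step 2: a trapped solution satisfies $R(r)>\frac34r^{1/\ell}$.* Assume the non-strict inequality on $[r,r_1]$. Since $R\le2\varrho$, we have $\int m=o(1)$, and Duhamel's formula gives $u\le4$ near the origin.

Let $\vartheta=\frac34(21/20)^{-1/\ell}$, and apply Duhamel's formula to (3.4) for $|y|\le\vartheta r^{1/\ell}$. The polynomial $Q$ does not affect derivatives of order at least three. By (3.10), the other sources contribute $o(1)$, and so does the part of the datum outside $[-0.8\varrho,0.8\varrho]$. Hence
$$\partial_y^\ell W=-\ell!+o(1),\qquad\partial_y^{\ell+1}W=o(1).\tag{4.4}$$
Together with $|X|_\infty\le1$, this gives
$$W=r-y^\ell+O(\varepsilon r),\qquad q=\ell y^{\ell-1}+O(\varepsilon r^{1-1/\ell})\qquad\text{for }|y|\le\vartheta r^{1/\ell}.\tag{4.5}$$

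Now let $y=\frac34r^{1/\ell}$ and $r'=\min(r_1,21r/20)$. Either (4.5) at time $r'$ or the form of the datum gives $W(r',y)\ge r/2$. Since $W_r\le5$, we get $W(r,y)\ge r/4>0$. So $R(r)>y$, and the claim follows by continuity.

*Step 3: a trapped solution does not blow up at a positive $r$.* Consider $q-\sigma u-K_0W$ on $\frac12r^{1/\ell}\le y\le R(r)$, for $r\ge r_*>0$. If $\sigma\ge0$ is small in terms of $r_*$, this function is nonnegative on the left side by (4.5), and at $r=r_1$ by Step 1. By (3.6) it is nonnegative throughout, so $m$ is bounded for $r\ge r_*$. The choice $\sigma=0$ also shows that $q\ge K_0W$ in this region.

*Step 4: some solution stays trapped.* By $W_r=Q-W_{yy}$ and (4.4), the numerator of $X_j$ has derivative $o(1)$ for $j=0$ and $O(1)$ for $j\ge1$. Hence
$$rX_j'=-(1-j/\ell)X_j+o(1).$$
So $X$ crosses the boundary of the cube strictly outward as $r$ decreases. Suppose that every solution reached this boundary at some $r>0$. By Lemma 4.1, the first point reached would depend continuously on $\omega$. This would define a retraction of the cube onto its boundary, which is impossible. Some solution is therefore trapped on all of $(0,r_1]$.

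For this solution $e^{K_0y}W$ is nonincreasing on $[\frac12r^{1/\ell},R(r)]$, so $0\le W\le Cr$ there. If $R(0+)>0$, then $W(0,\cdot)$ is smooth near $0$ and vanishes to the right of $0$, contrary to (4.4). So $R(0+)=0$. By Step 2, the solution blows up at $r=0$, and not with order 2. Finally, $|X|_\infty\le1$ and (4.4) give $v_j=0$ for $j<\ell$ and $v_\ell\ne0$. The order is therefore $\ell$.

It remains to treat $\ell=2$. By part (i), all data near a point of $\Sigma_4$ blow up. By part (iii), some of them belong to $\Sigma_2$. ∎

## 5 Conclusion and Discussion

We have determined when a divergence of the firing rate in (1.1) is a synchronization. For generic data it always is. The approach to the event is then universal: to leading order, $bN(t)$ does not depend on the data, the connectivity or the reset potential. Silent blow-ups exist, but they require at least one parameter to be tuned. The proofs carry over to the supercooled Stefan problem on a half-line by setting $\kappa=Q=1$ and deleting the reset terms. In that setting, Theorem 2.2 (i) and (iv) give the open set of data conjectured in [15].

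Several questions are left open. We treat only the first blow-up, and we exclude $b=V_F-V_R$, where Lemma 3.1 gives no bound on the total firing. We show that $\Sigma_\ell$ is covered by Lipschitz graphs, but not that it is a manifold. We also keep the diffusion coefficient constant. Finally, it would be interesting to know how the random discharge model cuts off the iterated logarithm law when its regularization parameter is small but positive.

## Appendix

### A The order is finite

We work in Case 2 of Proposition 3.5 and use the logarithmic convexity method of [1]. Let $\zeta$ be a cutoff that equals one on $|y|\le L/4$ and is supported in $|y|<L/2$. Put $s=\log(1/r)$ and $\psi(s,\xi)=(\zeta V)(r,\xi\sqrt r)$. In this appendix, norms and products are those of $L^2(G(1,\xi)d\xi)$. We have
$$\psi_s=\mathcal A\psi+F,\qquad\mathcal A=\partial_\xi^2-\tfrac\xi2\partial_\xi,\qquad F=r\zeta Q\mathbf 1_{y>R}+F_1,\qquad|F_1|\le Cr\mathbf 1_{|y|\ge L/4}.$$

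Beyond the front, $V=-P$ and $P\asymp r$. This has two consequences. First, the main term of $F$ is at most $C|\psi|\mathbf 1_{\xi>R/\sqrt r}$. Second, integration over $L/10\le y\le L/8$ gives $\|\psi\|^2\ge cr^2e^{-L^2/256r}$, whereas $\|F_1\|^2\le Ce^{-L^2/64r}$.

Put $H=\|\psi\|^2$ and $\phi=\|\psi_\xi\|^2/H$. We use the Gaussian inequality $\|\xi\psi\|\le C(\|\psi\|+\|\psi_\xi\|)$ and the bound $r/R^2\le Ce^{-s/3}$ to obtain
$$\|F\|^2\le Ce^{-s/3}(1+\phi)H.$$
Since $\langle\mathcal A\psi+\phi\psi,\psi\rangle=0$, differentiation gives
$$H\phi'=-2\|\mathcal A\psi+\phi\psi\|^2-2\langle\mathcal A\psi+\phi\psi,F\rangle\le\tfrac12\|F\|^2.$$
So $\phi$ is bounded. It follows that $(\log H)'=-2\phi+2\langle F,\psi\rangle/H\ge-C$, and hence $H\ge cr^C$.

If all the $v_j$ vanished, Taylor's formula would give $V=O((|y|+\sqrt r)^n)$ in $\Omega_{1/2}$ for every $n$. The complement of $\Omega_{1/2}$ has Gaussian weight $O(e^{-cr^{-1/3}})$. So $H$ would be smaller than every power of $r$, which is a contradiction. ∎

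### B Proof of Lemma 4.1

We use the forward variables of [6]:
$$\tau=\frac{e^{2t}-1}2,\qquad M=e^{-2t}N,\qquad s(\tau)=\int_0^\tau(V_Fe^{-t}-be^tM)\,d\tau',\qquad s_1=s-de^t.$$
Put $u_0=f_{\rm in}(V_F+\cdot)$, extended by zero. By [6, Section 3.1], $e^{-t}f(x,t)$ is the value at $y=s(\tau)+e^t(x-V_F)$ of
$$G(\tau)*u_0(y)+\int_0^\tau M(\tau')\big[G(\tau-\tau',y-s_1(\tau'))-G(\tau-\tau',y-s(\tau'))\big]d\tau',\tag{B.1}$$
and $M$ is the unique continuous solution of
$$
\begin{aligned}
M(\tau)={}&-2\,G(\tau)*u_0'(s(\tau))\\
&+2\int_0^\tau M(\tau')\big[G_y(\tau-\tau',s(\tau)-s(\tau'))-G_y(\tau-\tau',s(\tau)-s_1(\tau'))\big]d\tau'.
\end{aligned}\tag{B.2}
$$

*Parts (a) and (b).* The mean slope $a=(s(\tau)-s(\tau'))/(\tau-\tau')$ is a bounded affine function of $M$ in the supremum norm. The first kernel in (B.2) equals
$$-\tfrac12a\,(\tau-\tau')^{-1/2}G\big(1,a\sqrt{\tau-\tau'}\big).$$
The second kernel is smooth, because $s(\tau)-s_1(\tau')$ stays away from zero near the diagonal. The term containing $u_0'$ is a smooth function of $s(\tau)/\sqrt\tau$, uniformly in $\tau$.

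So the right side of (B.2) is $C^1$ in $(u_0,M)$ on any fixed time interval. Its derivative $\mathcal K$ in $M$ is a Volterra operator with kernel $O((\tau-\tau')^{-1/2})$, and so $1-\mathcal K$ is invertible. We apply the implicit function theorem on an interval slightly longer than $[0,t_1]$. It shows that $M$ is a $C^1$ function of the datum near $f_*$. In particular, nearby solutions do not blow up on that interval.

In the variable $x$, a variation of $M$ shifts the Gaussians in (B.1) by $O(\tau-\tau')$. Hence (B.1) is a $C^1$ function of the datum with values in $L^1$, and both it and its derivative are continuous in $t>0$. Let $\mathcal L$ be this derivative at $(f_*,t_1)$.

By (3.4), $\partial_tw$ is a fixed function of polynomial growth plus a combination of $w$, $w_x$ and $w_{xx}$, with coefficients polynomial in $x$ and $N$. It is therefore continuous in $(f_{\rm in},t)$ with values in $L^1(e^{\alpha x}dx)$. This proves (b). Since the drift is locally bounded, parabolic estimates up to the boundary bound $f(\cdot,t_1)$ in $C^{1,1/2}[V_F-d/2,V_F]$. Together with the continuity in $L^1$, this proves (a).

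*Part (c).* Let $\tau_1$ correspond to $t_1$. For $h\in\mathcal T$, put $\hat h(\tau)=G(\tau)*h(V_F+\cdot)$. The variation of $M$ is $-2(1-\mathcal K)^{-1}\hat h_y(\cdot,s(\cdot))$. Up to the change of variables, $\mathcal Lh$ is $\hat h(\tau_1)$ plus a bounded linear function of this variation. It therefore suffices to show that the closure of
$$\big\{\big(\hat h_y(\cdot,s(\cdot)),\ \hat h(\tau_1)\big):h\in\mathcal T\big\}\subset C[0,\tau_1]\times L^1(-\infty,s(\tau_1))$$
contains $(0,g)$ for every $g$ with zero integral.

Let a finite measure $\nu$ and a bounded function $\varphi_1$ annihilate this set. Define
$$\varphi(\tau,z)=\int_{(\tau,\tau_1]}G_y(\tau'-\tau,s(\tau')-z)\,d\nu(\tau')+\int_{-\infty}^{s(\tau_1)}G(\tau_1-\tau,y-z)\varphi_1(y)\,dy.$$
Then $\varphi_\tau+\varphi_{zz}=0$ for $z<s(\tau)$, and $\varphi$ is bounded for $z\le\min s-1$. The annihilation property says that $\varphi(0,\cdot)$ equals a constant $c_0$ on $(-\infty,0)$.

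We now use the backward uniqueness theorem of [12]. It implies that a bounded smooth solution of $\varphi_\tau+\varphi_{zz}=0$ on $[0,\tau_1)$ times a half-line, which vanishes at $\tau=0$, vanishes identically. No boundary condition is required. Thus $\varphi=c_0$ for $z<\min s-1$. By analyticity in $z$, the same holds for all $z<s(\tau)$. Letting $\tau\uparrow\tau_1$ gives $\varphi_1=c_0$ almost everywhere. So $(\nu,\varphi_1)$ annihilates $(0,g)$, and the Hahn–Banach theorem completes the proof. ∎
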